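\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\jj}{\mathfrak{j}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\At}{\widetilde{A}}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Coind}{Coind}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}

\newtheorem{thm}{Theorem}[section]
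\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title[The Specht problem for special Lie algebras]{The Specht problem for Lie subalgebras of associative PI-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in characteristic zero every Lie subalgebra of an associative PI-algebra has a finite basis of identities. More generally, this holds for every Lie algebra whose adjoint operators generate a PI-algebra, which removes the hypothesis of finite generation from a theorem of Iltyakov. We also prove that every finite dimensional Lie superalgebra has a finite basis of identities. The proof treats identities as tensor fields on spaces of representations, and substitutions as vector fields acting on them.
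\end{abstract}
\maketitle

\section{Introduction and results}

This paper is about the identities of an associative algebra regarded as a Lie algebra, over a field $k$ of characteristic zero. The simplest such identities express Lie nilpotency, and they are governed by the quotients $B_m$ of the lower central series of a free associative algebra of finite rank. Feigin and Shoikhet \cite{FS} discovered that substitution of variables makes $B_m$, $m\geq2$, a module over the Lie algebra of polynomial vector fields. This module has finite length \cite{DE}, and Arbesfeld and Jordan \cite{AJ} gave a linear bound for the tensor fields which occur in it. In particular, every subspace of $B_m$ closed under substitutions is finitely generated.

For arbitrary identities, the corresponding finiteness question is the Specht problem: do all identities of an algebra follow from finitely many of them? Kemer \cite{Ke} proved that they do for associative algebras. For Lie algebras in characteristic zero the problem is open (see the survey \cite{Dr}). The answer is positive for algebras with nilpotent commutator ideal (Krasilnikov), for the variety $\mathfrak{AN}_2$ (Volichenko), and for vector fields on the line \cite{DPWZ}. The closest earlier result to ours is the following. Let $\Ad(\g)$ be the associative algebra generated by the operators $\ad x$, $x\in\g$.

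\begin{thm}\cite{I}
If $\g$ is a finitely generated Lie algebra and $\Ad(\g)$ is a PI-algebra, then $\g$ has a finite basis of identities.
\end{thm}

This covers finite dimensional Lie algebras, but not the Lie algebra of a general associative PI-algebra, such as a matrix algebra over the infinite Grassmann algebra. Our main result removes the restriction.

\begin{thm}\label{main}
If $\g$ is any Lie algebra such that $\Ad(\g)$ is a PI-algebra, then $\g$ has a finite basis of identities. In particular, if $R$ is an associative PI-algebra, then the variety generated by the Lie algebra $(R,[\,,])$ is finitely based, and so are all of its subvarieties.
\end{thm}

Thus all special varieties of Lie algebras have the Specht property. We deduce this from a chain condition for superalgebras. Let $L$ be the free Lie superalgebra on countably many even and odd variables. Its enveloping algebra $A$ is a free associative algebra, and acts on $L$ by the adjoint action. Let $T_n\subset A$ be the ideal of ordinary identities of $n\times n$ matrices.

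\begin{thm}\label{acc}
The ideals of $L$ which contain $T_nL$ and are stable under all even endomorphisms satisfy the ascending chain condition.
\end{thm}

\begin{cor}\label{super}
Every finite dimensional Lie superalgebra has a finite basis of graded identities.
\end{cor}

\begin{rem}
In Kemer's theory, finiteness comes from ideals of identities which are closed under multiplication by traces. Here one also meets submodules which consist of closed differential forms, and these contain no such ideal. For Lie superalgebras they are the main difficulty, because a nonabelian minimal ideal need not be a direct summand. We show that the relevant de Rham cohomology is noetherian. The classification of simple Lie superalgebras enters only through Theorem \ref{kac}(2). The Specht problem for arbitrary Lie algebras is not settled here.
\end{rem}

Besides the methods of Kemer and Razmyslov \cite{Ke,Ra}, we use powers of the ideal of a diagonal to turn vector fields into multiplication operators. This device appears in various forms in \cite{AJ}, \cite{BF} and \cite{FKK}. The last of these papers proves noetherianity for products of tensor field modules on affine space, where the de Rham differential plays the same exceptional role; see also \cite{SST}.

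Section \ref{pre} fixes the language and states the results we quote. Section \ref{linked} introduces the class of modules on which we perform induction, and Section \ref{standard} realizes them as tensor fields. Theorem \ref{acc} is proved in Section \ref{accpf}, and Theorem \ref{main} and Corollary \ref{super} in Section \ref{mainpf}.

\section{Preliminaries}\label{pre}

Extending scalars, we assume that $k$ is algebraically closed. The letter $U$ denotes a finite dimensional superspace, and the elements of a homogeneous basis are called variables. All maps between superspaces are even. Commutative rings and tensor products are the ordinary ones, with no sign rule. We write $L(U)$ and $A(U)$ for the free Lie superalgebra and its enveloping algebra. Let $\At(U)$ be $A(U)$ with the two parity projections adjoined, so that $\At(U)$-modules are graded $L(U)$-modules. Let $\mathfrak D(U)$ be the Lie algebra of even derivations of $L(U)$.

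\begin{defn}
A \emph{T-module} $M$ assigns a vector space $M(U)$ to each $U$, and a linear map $w_*:M(U)\to M(U')$ to each homomorphism (substitution) $w:L(U)\to L(U')$, functorially, so that $w_*f$ depends polynomially on $w$.
\end{defn}

From now on $L$ and $A$ are regarded as T-modules. A T-module is graded by degree and generated by its multilinear elements. So a finitely generated T-module is a quotient of a finite sum of modules $L^{\ot r}$.

Let $M^{[s]}(U)$ be the space of elements in the variables of $U$ and $s$ new variables $y_1,\dots,y_s$ which are linear in each $y_i$, summed over all choices of parities of the $y_i$. The algebra $\At(U)^{\ot s}$ acts on it by the substitutions $y_i\mapsto u_iy_i$. For $g\in M^{[s]}(U)$ and $v\in L(U)^{\ot s}$, we write $g[v]\in M(U)$ for the result of substituting $v$ for the $y_i$.

We call $M$ \emph{bounded} if the Young diagrams for $GL(U_{\bar0})\times GL(U_{\bar1})$ occurring in $M(U)$ have at most $n$ rows, with $n$ independent of $U$. A space $U\supset k^{n|n}$ is then called \emph{large}. For any $M$, a $\mathfrak D(U)$-stable subspace of $M(U)$ is stable under all endomorphisms of $L(U)$, since formal automorphisms are dense among them. Hence it is the value at $U$ of the submodule it generates. If $M$ is bounded and $U$ is large, this is a bijection between such subspaces and submodules of $M$.

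\begin{defn}
A \emph{T-algebra} is a bounded T-module $C$ with a compatible multiplication making each $C(U)$ a finitely generated, connected, graded commutative algebra. A \emph{$C$-module} is a T-module $N$ with a compatible action of $C$. It is \emph{coherent} if it is bounded and each $N(U)$ is a finite $C(U)$-module. A \emph{base algebra} is a T-algebra $K$ on which every substitution acts through its linear part.
\end{defn}

The words ``submodule'', ``finitely generated'' and ``noetherian'' for $C$-modules always take substitutions into account. If $N$ is coherent, each $N^{[s]}(U)$ is a finite $C(U)$-module. Associated primes are stable under derivations, so a coherent module has a finite filtration whose quotients are torsion free over quotient domains of $C$.

For a dimension vector $n=(n_0,n_1)$, the \emph{trace algebra} $C_n$ is the T-algebra generated by the traces of elements of $\At$ in the generic graded representation of dimension $n$. It is a ring of invariants of $GL_{n_0}\times GL_{n_1}$, and its points are the semisimple representations. A T-algebra is \emph{admissible} over $K$ if it is a quotient of a tensor product of $K$ with finitely many trace algebras.

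We use three results from PI-theory, all of which can be found in \cite{KKR}.

\begin{thm}\label{raz}\cite{Ra}
There is an ideal $\cc_n\subset C_n$, stable under substitutions, whose zeros are exactly the nonsimple representations, and each of whose elements is the scalar by which some element of $\At$ acts in the generic representation.
\end{thm}

Namely, $\cc_n$ is spanned by the values of a multilinear central polynomial alternating in $(n_0+n_1)^2$ variables.

\begin{thm}[Shirshov]\label{shir}
Let a PI-algebra over a commutative $k$-algebra have finitely many generators, all monomials in which are integral. Then it is a finite module.
\end{thm}

Let $J\supset T_n$ be an ideal of associative identities in $A_+$. Its \emph{Kemer index} is the lexicographically largest pair $(d,s)$ such that, for every $\mu$, some multilinear polynomial outside $J$ alternates in $\mu$ sets of $d$ variables and in $s$ further sets of $d+1$ variables.

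\begin{thm}\label{kemer}\cite{Ke,AKK}
A finitely generated PI-algebra satisfies $T_n$ for some $n$. Every $J$ as above, $J\neq A_+$, is the ideal of identities of a finite product of finite dimensional algebras $R_i$, which can be chosen so that its Kemer index is the largest of the pairs $(\dim R_i/\mathrm{rad}\,R_i,\ \nu_i-1)$. Here $\nu_i$ is the nilpotency index of $\mathrm{rad}\,R_i$.
\end{thm}

We also need the following facts on finite dimensional Lie superalgebras over an algebraically closed field.

\begin{thm}\label{kac}\cite{K,C}
\begin{enumerate}
\item A nonabelian minimal ideal $S$ of a Lie superalgebra is isomorphic to $\s\ot\Lambda$, with $\s$ simple and $\Lambda$ a Grassmann algebra. One has $\Der S=(\Der\s\ot\Lambda)\rtimes\Der\Lambda$, and the ambient superalgebra acts transitively on $\Lambda$.
\item For $\s$ simple, $\Out\s=\Der\s/\s$ has dimension at most one, or is two dimensional and not nilpotent, or is $\mathfrak{sl}_2$. So its nilpotent subalgebras have dimension at most one.
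\end{enumerate}
\end{thm}

\subsection{Dimension and level}
Let the T-algebra $C$ be a domain. A point of $\mathrm{Spec}\,C(U)$ is a collection of tensors, supported on a smallest graded subspace of $U^*$. For large $U$, this subspace has a generic dimension $(a_0,a_1)$ independent of $U$. Mapping to the Grassmannian gives
$$\dim C(k^{n|n})=\dim C(k^{a_0|a_1})+a_0(n-a_0)+a_1(n-a_1).$$
So this function, which we call $\dim C$, lies in the set of functions $an+b$ with integers $a\geq0$, $b\geq-a^2$. If $C\neq k$, so does $\dim C-1$. This set is well ordered by eventual dominance.

For a T-module $M$, let $\dim M$ be the least $\delta$ in this set such that, for large $n$, all the graded spaces $M^{[s]}(k^{n|n})$ have Gelfand--Kirillov dimension at most $\delta(n)$. The \emph{level} $\ell(M)$ is the least $\delta$ bounding the dimensions of the finitely generated T-submodules of $M$. Neither invariant increases on passing to a subquotient. A nonzero torsion free coherent module over $C$ has dimension $\dim C$, and a coherent torsion module has smaller dimension.

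\subsection{Functions on a Lie superalgebra}
Let $\g$ be a finite dimensional Lie superalgebra over an algebraically closed field $F\supset k$. Let $\OO_\g(U)$ be the ring of polynomial functions on $\Hom(U,\g)$. Then $\OO_\g$ is a bounded T-module. For a finite dimensional $\g$-module $V$, let $C_V\subset\OO_\g$ be the image of $C_{\dim V}$. It is an algebra over $k$, not over $F$. The image of a base algebra in $\OO_\g$ is constant along $[\g,\g]$.

\begin{lem}\label{finite}
Suppose that $C_S$ is integral over $C_V$ for each composition factor $S$ of $\g$. Then the image of $L$ in $\OO_\g\ot_F\g$, and every finitely generated T-submodule of $\OO_\g$, span coherent $C_V$-modules.
\end{lem}
\begin{proof}
The first claim is Theorem \ref{shir} for the operators $\ad x_i$. The consequences of a multilinear function of degree $r$ are $r$-linear in the values of Lie elements, which gives the second.
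\end{proof}

For large $U$, let $\Omega$ be an algebraically closed field containing $\OO_\g(U)$. The \emph{generic point} is a surjection $L(U)_\Omega\to\g_\Omega$. It turns simple $\g$-modules into simple $\At(U)_\Omega$-modules. For a T-submodule $M\subset\OO_\g$, let $\jj(M)\subset\g$ be the ideal of directions along which all elements of $M$ are constant. Every $\Omega$-point is obtained from the generic one by a substitution. Hence
\begin{equation}\label{span}
M^{[1]}(U)\ \text{spans}\ (\g/\jj(M))^*_\Omega\ \text{at the generic point.}
\end{equation}

\section{Linked modules}\label{linked}

A coherent module need not be finitely generated under substitutions alone: on $C_{(1,0)}$ they act only through their linear parts. The following test in one variable excludes such behavior. Let $x$ be an even variable, and let $t_i$ act on $M^{[s]}(x)$ by $y_i\mapsto[x,y_i]$.

\begin{defn}
A module $M$ over a base algebra $K$ is \emph{linked} if $M^{[s]}(x)$ is a finite $K(x)[t_1,\dots,t_s]$-module for every $s$. A \emph{linked coherent module} is a linked $K$-module which is coherent over some admissible algebra.
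\end{defn}

The modules $K$ and $L$ are linked, over $K$ and $k$ respectively. The property is preserved by subquotients and finite sums, and by tensor products (over the tensor product of the bases). If $N$ is a linked $C$-module and $N'$ is a coherent one, then $N\ot_CN'$ is linked, because coefficients in $C(x)$ can be moved to the first factor.

\begin{prop}\label{descent}
Let $C$ be admissible over $K$. A linked, finitely generated $C$-module $M$ is finitely generated over $K$.
\end{prop}
\begin{proof}
Let $M^+$ be spanned by the elements $g[v]$ with $g\in M^{[1]}$, $v\in[L,L]$. It is a $C$-submodule. By induction on degree, it suffices to show that $Q=M/(K_+M+M^+)$ has finite length.

Both $K_+$ and the $t_i$ kill $Q^{[s]}(x)$, so this space is finite dimensional. Hence a power of any homogeneous $c\in C(x)_+$ kills the finitely many multilinear generators $q(y_1,\dots,y_s)$ of $Q$. We may substitute for $x$ and the $y_i$ independently, so all consequences of this power annihilate $Q$.

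At a zero of the annihilator of $Q$, every even element of $L$ therefore acts nilpotently in each representation involved. So does every odd element $v$, as $2v^2=[v,v]$. By Engel's theorem for superalgebras, all traces of positive degree vanish there. Thus a power of $C_+$ kills $Q$. Since substitutions act on $Q$ through their linear parts, $Q$ has finite length.
\end{proof}

\begin{lem}\label{layers}
The T-module $L/T_nL$ has a finite filtration whose factors are quotients of linked coherent modules with base $k$.
\end{lem}
\begin{proof}
Let $J$ and $R_i$ be as in Theorem \ref{kemer}, with index $(d,s)$, and take $\mu$ large. Let $J'$ be the sum of $J$ and the values of all multilinear polynomials $f$ alternating in $\mu$ sets of $d$ variables and $s$ sets of $d+1$ variables. Then $J'=A_+$, or $J'$ has smaller index.

Such an $f$ vanishes on the $R_i$ whose pair is smaller than $(d,s)$. Evaluate it on another $R_i$, on semisimple and radical elements. In a nonzero evaluation, each set of $d+1$ variables takes one radical value, and no other radical value occurs. So for a set $y_1,\dots,y_d$ of the first kind,
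$$\sum_jf(\dots,uy_j,\dots)=\tr(u\,|\,R_i/\mathrm{rad}\,R_i)\,f.$$
Thus $J'/J$ is a module over the traces of even elements $u$. These form a quotient of $C_{(d,d)}$, over which every monomial is integral on these $R_i$. By Theorem \ref{shir}, $J'/J$ is coherent.

Now $J'L/JL$ is a quotient of $N=(J'/J)\ot_AL$, which is coherent because $L(U)=A(U)U$. The space $A^{[s]}(x)$, and hence $(J'/J)^{[s]}(x)$, is finite over the ring generated by the $t_i$ and right multiplication by $x$. In $N$, this last operator becomes $\ad x$ on $L$, which is a sum of operators $t_i$. So $N$ is linked. Starting from $J=T_n$ and iterating, we reach $A_+$. The last factor $L/A_+L$ has finite length.
\end{proof}

\begin{prop}\label{covers}
Let $Y$ be a finitely generated $K$-module which is a subquotient of some $\OO_\g$. Then $Y$ has a finite filtration whose factors are quotients of linked coherent modules of level at most $\ell(Y)$ and dimension at most $\dim Y$.
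\end{prop}
\begin{proof}
We first show how to reduce dimension. Let $N\to Y'$ be a map of $K$-modules, with $N$ linked and coherent over an admissible domain $C$, and $\dim C>\dim Y'$. By Proposition \ref{descent}, $N$ has finitely many multilinear generators $f_i(y_1,\dots,y_{s_i})$ over $K$. For large $U$, the map
$$C(U)\to\bigoplus_iY'^{[s_i]}(U),\qquad c\mapsto(cf_i),$$
has nonzero kernel, by comparison of growth. Substituting independently in $c$ and the $f_i$, we see that $N\to Y'$ kills $\mathfrak aN$ for a nonzero ideal $\mathfrak a\subset C$. Filter $N/\mathfrak aN$ by torsion free modules over domains, and repeat. Dimensions are well ordered, so we end with modules of dimension at most $\dim Y'$.

Let $Y_0$ be the T-submodule generated by a finite set of generators of $Y$. For large $n$, the ideal $T_nL$ vanishes on $\g$, so $Y_0$ is a quotient of a finite sum of modules $(L/T_nL)^{\ot r}$. By Lemma \ref{layers} and the previous paragraph, $Y_0$ is filtered by quotients of linked coherent modules $N_i$ with base $k$ and $\dim N_i\leq\dim Y_0\leq\ell(Y)$. Then $Y$ is filtered by quotients of the $K\ot N_i$, which have level at most $\ell(Y)$. Apply the previous paragraph again.
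\end{proof}

By Lemma \ref{layers}, Theorem \ref{acc} follows from the next statement, which we prove in Section \ref{accpf}.

\begin{thm}\label{noeth}
Every linked coherent module is noetherian over its base $K$.
\end{thm}

\section{Standard modules}\label{standard}

Consider a Lie superalgebra
$$\g=\h\ltimes(\mathfrak a\oplus\mm_1\oplus\dots\oplus\mm_r),$$
where the second factor is abelian, $\mathfrak a$ is a trivial $\h$-module, and the $\mm_i$ are nontrivial simple $\h$-modules. Let $\Theta$ be the set of isomorphism classes of nontrivial composition factors of $\g$. We call them \emph{types}, and call $\g$ \emph{standard} if $\h$ acts faithfully on their sum.

A type is \emph{external} if it is not a composition factor of $\h$. It is \emph{internal} if it is a nonabelian minimal ideal of $\h$ acting trivially on all external types. Let $\Sigma=\{S_a\}$ be the set of external and internal types, and put $V=\bigoplus_aS_a$.

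A minimal ideal $S$ acts trivially on $\h/S$. So an internal type acts trivially on every other type, and occurs once in $\h$. If $\g$ is standard, then $V$ is faithful. Indeed, a nonabelian minimal ideal in the kernel would be internal and act trivially on itself, and an abelian one would act trivially on every type. So the composition factors of $\h$ occur in $\mathrm{End}\,V$, and $C_S$ is integral over $C_V$ for all $S\in\Theta$.

\begin{defn}
Let $\g$ be standard, with a homomorphism $K\to\OO_\g$. A \emph{standard module} is a linked coherent $KC_V$-submodule of $\OO_\g$ whose elements are linear in each $\mm_i$.
\end{defn}

By Lemma \ref{finite}, its level is at most $\dim C_V$.

For internal $S_a$, let $r_a$ be the number of $\mm_i$ of type $S_a$, and identify each of them with $S_a$. The symmetric group on $r_a$ letters permutes them. Suppose that $f\in\OO_\g$ is linear in each $\mm_i$ and isotypic for each of these groups. Let $I$ be the set of internal $a$ for which $f$ is alternating; this includes those with $r_a\leq1$. Let $\g'$ be obtained from $\g$ by deleting the $\mm_i$ of types $S_a$, $a\in I$. These $S_a$ are ideals of $\g'$, and $f$ is a differential form on $\Hom(U,\g')$, of degree $r_a$ along $\Hom(U,S_a)$. The partial de Rham differentials $d_a$ commute with substitutions. For $J\subset I$ put $d_J=\prod_{a\in J}d_a$.

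\begin{lem}\label{key}
If $d_If\neq0$, the T-module generated by $f$ contains a nonzero $C_V$-module.
\end{lem}
\begin{proof}
Take a large set of variables $z$, disjoint from the variables $x$ of $f$. In this proof $L$, $\At$ and the trace algebras are formed in the variables $z$. To each $S_a\in\Sigma$ attach some \emph{slots} and an element $\omega_a$ of a tensor power of $C_{\dim S_a}$, with one factor for each slot. Writing $c^{(j)}$ for $c$ placed in slot $j$, we take:
\begin{itemize}
\item for external $a$, one slot and $\omega_a=1$;
\item for internal $a\notin I$, two slots and $\omega_a=(c^{(1)}-c^{(2)})^2$;
\item for $a\in I$, $r_a+1$ slots and $\omega_a=\det(c_i^{(j)})_{0\leq i,j\leq r_a}$, with $c_0=1$.
\end{itemize}
The various $c$ and $c_i$, $i\geq1$, involve disjoint sets of variables, and their values on the module $S_a$ are not constant along the ideal $S_a$. Such traces exist since $S_a$ acts nontrivially on itself. Let $\omega=\bigotimes\omega_a$, let $s$ be the number of slots, and let $\mathbf S$ be the $s$-tuple of their types.

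\emph{Isolating the slots.} For an $s$-tuple $\mathbf S'$ of composition factors of $\g$, let $P(\mathbf S')\subset\At^{\ot s}$ be the annihilator of $\bigotimes S'_i$ at the generic point. The quotient is a finitely generated prime PI-algebra. Its Gelfand--Kirillov dimension is the transcendence degree of the field generated by the $C_{S'_i}$, and this is maximal for $\mathbf S$. So $P(\mathbf S')\subset P(\mathbf S)$ forces equality, and then $\mathbf S'$ is the conjugate of $\mathbf S$ by some $\tau\in\mathrm{Aut}(\Omega/k)$.

Let $\rr=\ker(L_\Omega\to\h_\Omega)$. It is the kernel of the action on $\mathbf S$, and acts trivially on $\mathbf S'$. Comparing codimensions gives $\tau\rr=\rr$. Hence $\tau$ permutes the external types, and then also the internal ones. Let $\Gamma$ be the set of permutations of $\Sigma$ arising in this way.

For external $a$, let $\kk_a$ be the sum of the $\mm_i$ of type $S_a$. For internal $a$, add to this sum the ideal $S_a\subset\h$, so that
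$$\kk_a=S_a\ot E_a,\qquad E_a=F[\epsilon_1,\dots,\epsilon_{r_a}]/(\epsilon)^2,$$
and $\g$ acts $E_a$-linearly. Each $\kk_a$ is an ideal containing all composition factors of type $S_a$. For $\sigma\in\Gamma$, let $\kk^\sigma\subset\g^{\ot s}$ have $\kk_{\sigma a}$ in the slots of $a$. Let $\mathfrak b$ be a high power of the intersection of those $P(\mathbf S')$ not contained in $P(\mathbf S)$. Then the value on $\g$ of any $v\in\mathfrak bL^{\ot s}$ is a sum $\sum_{\sigma\in\Gamma}v^\sigma$ with $v^\sigma\in\kk^\sigma$. Since $\mathfrak b\not\subset P(\mathbf S)$, the components $v^{\mathrm{id}}$ span $\kk^{\mathrm{id}}$ at the generic point.

\emph{Substituting.} Let $g(x;y_1,\dots,y_s)$ be an $s$-fold partial linearization of $f$, and let $\psi$ lie in the tensor product, over the slots, of the ideals $\cc_{\dim S_a}$. By Theorem \ref{raz}, an element of $\At^{\ot s}$ acts on each $\kk^\sigma$ as multiplication by the value $\psi^\sigma\omega^\sigma$ of $\psi\omega$. Here traces in internal slots are taken over $E_{\sigma a}$. So $\sum_\sigma g[\psi^\sigma\omega^\sigma v^\sigma]$ is a consequence of $f$.

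Write $e$ and $e_i$ for the $\epsilon$-parts of $c$ and $c_i$. For internal $a\notin I$ we have $\omega_a^\sigma=-2e\ot e$, and the term of $\sigma$ vanishes if $\sigma a\in I$. For $a\in I$, each term of $\omega^\sigma_a$ has a factor $\epsilon$ in $r_a$ slots, and the term of $\sigma$ vanishes if $r_{\sigma a}<r_a$. So only those $\sigma$ contribute which preserve $I$ and the numbers $r_a$, $a\in I$. For these, one more factor $\epsilon$ in any slot gives zero. Our consequence therefore equals
\begin{equation}\label{conseq}
\sum_\sigma\bar\psi^\sigma g_\sigma,\qquad g_\sigma=g[\omega^\sigma v^\sigma],
\end{equation}
where $\bar\psi^\sigma\in\OO_\g$ is the reduction of $\psi^\sigma$ modulo the $\epsilon$'s.

We can choose $g$ and $v$ with $g_{\mathrm{id}}\neq0$. Indeed, $e$ and the $e_i$ take arbitrary values as $z$ varies. For $a\in I$ and $e_i=\epsilon_i$, the slots of $a$ compute the coefficients of $d_a$. For internal $a\notin I$ and $e=\epsilon_i+\epsilon_j$, they compute the coefficients of the symmetrization in the positions $i,j$. These symmetrizations have no common kernel on our isotypic component. For external $a$, they compute derivatives along $\kk_a$, in which $f$ has positive degree. These operators involve disjoint sets of coordinates, so a suitable product of them does not kill $f$.

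The homomorphisms $\psi\mapsto\bar\psi^\sigma$ are distinct and nonzero, hence linearly independent. So \eqref{conseq} is nonzero for some $\psi$. Finally, $C_V$ is generated by sums $\sum_a\tr(u\,|\,S_a)$. Placing the $a$-th summand in a slot of $a$ gives an element whose reduced value is the same for all $\sigma$. Multiplying $\psi$ by such elements, in any number of variables, multiplies \eqref{conseq} by an arbitrary element of $C_V$.
\end{proof}

\begin{lem}\label{embed}
Let $N\neq0$ be linked, coherent and torsion free over an admissible domain $C$. There are a standard $\g$, an embedding $C\subset\OO_\g$, and a nonzero map of $C$-modules $N\to\OO_\g$, whose image $N'$ has the following properties.
\begin{enumerate}
\item Every type is a composition factor of $\g/\jj(N')$.
\item The module $KC_VN'$ is standard, and $\dim KC_V=\dim C$.
\item We have $\dim C_V\leq\ell(N)$.
\end{enumerate}
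\end{lem}
\begin{proof}
Fix a large $U'$, an algebraic closure $F$ of $\Frac C(U')$, and a nonzero $C(U')$-linear map $\lambda:N(U')\to F$. Send $f\in N(U)$ to the function $w\mapsto\lambda(w_*f)$ on $\Hom(U,L(U')_F)$, and treat $C$ in the same way. These functions are constant along the ideal
$$\{v\in L(U')_F:\ \lambda(g[v])=0\text{ for all }g\in N^{[1]}(U')\},$$
which has finite codimension by coherence. So we obtain a finite dimensional $\g$, an embedding $C\subset\OO_\g$, and a nonzero map $N\to\OO_\g$.

For any such data, let $\nn\subset\g$ be the kernel of the action on the composition factors of $\g$, and let $\h=\g/\nn$. Choose the data with $\dim\h$ minimal. By Proposition \ref{descent} and Lemma \ref{finite}, the image of $N$ spans a coherent module over $KC_\g$, the algebra generated by $K$ and the adjoint traces. This module is stable under $C$, so $C$ is integral over $KC_\g$. Hence $C$ is constant along $\nn_1=\nn\cap[\g,\g]$, and the image of $N$ has bounded degree along $\nn_1$.

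Choose ideals $\nn_1\supset\nn_2\supset\cdots$ with simple quotients, and split this filtration linearly. Give $\g/\nn_1$ weight $0$ and $\nn_i/\nn_{i+1}$ weight $3^i$. Rescaling by these weights degenerates $\g$ to $(\g/\nn_1)\ltimes\bigoplus_i\nn_i/\nn_{i+1}$, with abelian second factor. Taking the component of top weight gives a nonzero $C$-linear map from $N$ to functions on this degeneration. The algebra $\g/\nn_1$ is the product of $\h$ and an abelian algebra. Now take a nonzero component which is homogeneous in each nontrivial $\nn_i/\nn_{i+1}$, discard the summands in which it has degree zero, and linearize in the others. We obtain new data with $\g$ of the shape described at the start of this section, and with $N'$ linear in each $\mm_i$.

Minimality, applied to $\g/\jj(N')$, shows that $\h$ acts faithfully on the composition factors of this quotient. So $\g$ is standard, and $\jj(N')$ maps to zero in $\h$. It contains no $\mm_i$, which proves (1).

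Each $u\in\At(U)$ acts on the finite $C(U)$-module $N'^{[1]}(U)$. By (1) and \eqref{span}, its eigenvalues on every type are integral over $C$. So $CC_V$ is coherent over $C$, and $CC_VN'$ is linked. As above, $KC_VN'$ is coherent over $KC_V$, and $C$ is integral over $KC_V$. This proves (2).

For (3), project $N'$ onto a nonzero isotypic component. For $a\in I$ there is $c_a\in C$ with $d_ac_a\neq0$, because $C_{S_a}$ is algebraic over $C$. Multiplying a nonzero element by these $c_a$, in disjoint new variables, gives $f$ with $d_If\neq0$. By Lemma \ref{key}, the T-module generated by $f$ has dimension at least $\dim C_V$.
\end{proof}

\begin{lem}\label{subq}
Let $N$ be a standard module over $C=KC_V$. Apply Lemma \ref{embed} to a torsion free $C$-subquotient of $N$, and mark the resulting data with the index $1$. Then either $|\Theta_1|<|\Theta|$, or else $|\Theta_1|=|\Theta|$, $KC_{V_1}=C$ and $r_1\leq r$.
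\end{lem}
\begin{proof}
Let $U$ be large, let $Q=\Frac C(U)$, and take both generic points over a common field $\Omega\supset Q$. An automorphism of $\Omega/Q$ fixes the semisimple module $V$ up to isomorphism. So it preserves $\rr=\ker(L_\Omega\to\h_\Omega)$ and permutes $\Theta$. Hence $\rr$ is defined over $Q$, and so is the common annihilator in $\At_\Omega$ of the types and the trivial modules. A power of this annihilator kills $N^{[1]}(U)\ot_{C(U)}Q$, and therefore kills the corresponding space for $N'_1$. By \eqref{span} and Lemma \ref{embed}(1), $\Theta_1\subset\Theta$.

If equality holds, then $\rr_1=\rr$ and $V_1\cong V$. At the generic point, $[L,\rr]$ maps onto $\bigoplus\mm_i$. So $r$ is the largest $s$ such that $g[v]\neq0$ for some $g\in N^{[s]}(U)$ and $v\in[L_Q,\rr_Q]^{\ot s}$. This number does not increase in a subquotient.
\end{proof}

\section{Proof of Theorem \ref{acc}}\label{accpf}

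We prove Theorem \ref{noeth} for all base algebras at once, by lexicographic induction on level and dimension. We first reduce to closed forms on a standard superalgebra. We then treat the case of several types, where the traces of a second type lower the level. The last two steps deal with a single type.

Fix $(e,\delta)$, and assume the theorem for modules with $(\ell,\dim)<(e,\delta)$. Call a module \emph{small} if it has level at most $e$ and dimension less than $\delta$. Small linked coherent modules are noetherian. By Proposition \ref{covers}, so are small finitely generated $K$-subquotients of any $\OO_\g$.

\subsection{Step one.}
By Lemma \ref{embed} and induction on rank, it suffices to treat standard modules $N$ with $\dim C_V\leq e$ and $\dim KC_V\leq\delta$. Put $C=KC_V$. The \emph{length} of $N$ is the maximal number of nontorsion factors in a filtration by $C$-submodules; it is bounded by the rank at a large $U$. We use a second induction, on the triple ($|\Theta|$, $r$, length).

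The module $N$ embeds in the sum of its isotypic projections, so we may assume that it is isotypic. We keep the notation $I$, $\g'$, $d_a$ of Section \ref{standard}. If $N_0\subset N$ is a nonzero $C$-submodule, then
\begin{equation}\label{quot}
N/N_0\ \text{is noetherian.}
\end{equation}
Indeed, its torsion submodule is small. By Lemmas \ref{embed} and \ref{subq}, the rest is filtered by submodules of standard modules with a smaller triple.

Let $M\subset N$ be a $K$-submodule not contained in $\ker d_I$. By Lemma \ref{key} it contains such an $N_0$, which is finitely generated over $K$ by Proposition \ref{descent}. By \eqref{quot}, $M$ is finitely generated. It remains to prove that $N\cap\ker d_I$ is noetherian, and we may assume $I\neq\emptyset$.

\subsection{Step two.}
Suppose that $|\Theta|\geq2$. Let $C_\Theta$ be generated by all $C_S$, $S\in\Theta$, and let $C'=KC_\Theta$, a finite extension of $C$. For $a\in I$, the differential $d_a$ kills $K$ and every $C_S$ with $S\neq S_a$.

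Let $\mathcal V_a$ consist of the $S_a$-valued elements in the $C_\Theta$-span of the image of $L$ in $\OO_{\g'}\ot\g'$. It is coherent by Lemma \ref{finite}. It is nonzero: take $u\in\At$ with an eigenvalue on $S_a$ which does not occur on $\g'/S_a$, and apply to $L$ the characteristic polynomial of $u$ on $\g'/S_a$, evaluated at $u$. A \emph{vertical field} is a vector field $\xi$ which moves one variable in a direction $v\in\mathcal V_a$.

\begin{lem}\label{lattice}
The module $N$ lies in a space $\DD=\bigoplus_{\mathbf q}\DD^{\mathbf q}$ of forms along the $S_a$, $a\in I$, which is stable under $C'$, the $d_a$, and contractions with vertical fields, and in which each multihomogeneous piece $\DD^{\mathbf q}$ is a standard module.
\end{lem}
\begin{proof}
Fix an integer $l$ and a finite set $\Phi$ of affine linear functions on $\g'$. Consider the span of products of at most $l$ factors $\phi(v)$ or $d_a\phi(v)$, with $\phi\in\Phi$ and $v\in L$, and any number of factors from $C'$ and the $d_aC'$. Let $\FF$ be the part of it which is linear in the $\mm_i$ remaining in $\g'$. For suitable $l$ and $\Phi$ it contains $N$, since $N$ is finitely generated. Each $\FF^{\mathbf q}$ is coherent by Lemma \ref{finite}. The space $\FF$ is stable under the $d_a$, as $d_ad_b\phi(v)=0$. It is stable under contractions, as a vertical field is a $C'$-linear combination of derivations of $L$.

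Let $\DD^{\mathbf q}$ be the largest linked $C'$-submodule of $\FF^{\mathbf q}$. Then $\DD\supset C'N$. The $C'$-module $d_a\DD^{\mathbf q}+d_aC'\cdot\DD^{\mathbf q}$ is linked, so $\DD$ is stable under $d_a$.

For $g\in(\DD^{\mathbf q})^{[1]}$ and $v\in\mathcal V_a$, let $g\{v\}$ be obtained by setting $d_ay=v$, and setting $y$ and the other $d_by$ to zero. These elements span a $C'$-submodule of $\FF$ containing all contractions of $\DD^{\mathbf q}$ along $S_a$. We check that it is linked. Moving coefficients to $g$, we may restrict $v$ to a finite set in each $\mathcal V_a^{[s]}(x)$. The operator $t$ belonging to $y$ satisfies $(tg)\{v\}=g\{[x,v]\}$, and $[x,v]=\sum t_iv$, the sum being over the variables $y_i$ of $v$. So finiteness for $\DD^{\mathbf q}$ implies finiteness for this submodule.
\end{proof}

\begin{lem}\label{cohom}
In every multidegree, the cohomology of $d_a$ on $\DD$ is noetherian.
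\end{lem}
\begin{proof}
Let $Z=\DD^{\mathbf q}\cap\ker d_a$, and let $H$ be its quotient by the image of $d_a$. Choose $S\in\Theta$ other than $S_a$, and put $R=C_S$. Then $R_+\neq0$, and $Z$ is an $R$-module.

Filter $\DD^{\mathbf q}$ by the submodules $R_{\geq j}\DD^{\mathbf q}$, where $j$ refers to degree. This filtration is finite in each degree. Let $R^0$ be the base algebra obtained from $R$ by letting substitutions act through their linear parts. The associated graded module is a quotient of $R^0\ot(\DD^{\mathbf q}/R_+\DD^{\mathbf q})$. This is a linked coherent module with base $K\ot R^0$. By Lemma \ref{finite}, its level is at most $\dim(C_\Theta/R_+C_\Theta)<e$, so it is noetherian. Hence $\DD^{\mathbf q}$ is noetherian over $K\ot R$. So $Z$ is finitely generated over $K\ot R$, and by Proposition \ref{descent} it is finitely generated over $K$.

It remains to show that $H$ is small. Fix $s$ and a large $U$, and put $b=\dim C(U)$. Take a homogeneous vertical field $\xi$ along $S_a$ and a homogeneous $c\in C_{S_a}(U)$ with $\xi c\neq0$. The Lie derivative $\Lie_\xi$ acts on the torsion free module $(\DD^{\mathbf q})^{[s]}(U)$, whose component of degree $m$ has dimension $O(m^{b-1})$. Since $c$ is transcendental over the constants of $\xi$, the sum $\sum_ic^i\ker\Lie_\xi$ is direct. So $\ker\Lie_\xi$ has Gelfand--Kirillov dimension at most $b-1$, and then so does the cokernel of $\Lie_\xi$ on $Z^{[s]}(U)$. By Cartan's formula, this cokernel maps onto $H^{[s]}(U)$. Hence $\dim H\leq\dim C-1$.
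\end{proof}

We now work modulo noetherian modules, so that each $d_a$ is exact on $\DD$. Then $d_a$ is exact on $d_J\DD$ whenever $a\notin J$. To pass from $J$ to $J\cup\{b\}$, use the exact sequence
$$0\to d_bd_J\DD\to d_J\DD\xrightarrow{d_b}d_bd_J\DD\to0$$
and induction on the degree along $S_b$. Let $\mathbf p=(r_a)_{a\in I}$. By the induction on $r$, all $\DD^{\mathbf q}$ of total degree less than $|\mathbf p|$ are noetherian. So $d_a$ is injective on $d_J\DD^{\mathbf p}$ for $a\notin J$, and $d_I$ is injective on $\DD^{\mathbf p}$. That is, $N\cap\ker d_I$ is noetherian.

\subsection{Step three.}
We are left with the case $\Theta=\{S\}$, where $S$ is internal. Now $C=KC_S$, the quotient $\dd=\g'/S$ is nilpotent, and $N$ consists of forms of some degree $p$ along $S$ on $X=\Hom(U,\g')$. Write $d$ for the differential, and choose a term $\gamma$ of the lower central series of $L$ which vanishes on $\dd$.

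An even element $v\in S$ defines the vector field $\zeta_v:\rho\mapsto[v,\rho]$. Let $N_0\subset N$ be the $C$-submodule killed by contraction with all $\zeta_v$. We claim that $N_0\neq0$ if $N\neq0$. For even $v\in\gamma$ and $c\in\cc_{\dim S}$, both $v$ and $cv$ are values of Lie elements. So $N$ is stable under
$$\Lie_{c\zeta_v}-c\Lie_{\zeta_v}=dc\wedge\iota_{\zeta_v}.$$
This operator lowers the number of contractions with fields $\zeta$ needed to kill a form, because traces are invariant. For $v$ and $c$ in new variables, it can be chosen not to kill a given form outside $N_0$. This proves the claim. By \eqref{quot}, it suffices to show that $Z=N_0\cap\ker d$ is noetherian. By Cartan's formula, the forms in $Z$ are also invariant under the $\zeta_v$.

Write $S=\s\ot\Lambda$ as in Theorem \ref{kac}. Let $\dd_*\subset\dd$ be the stabilizer of the maximal ideal $\Lambda_+$, and let $\chi:\dd_*\to\Out\s$ be the natural map. The quotient $\dd/\dd_*$ is purely odd, and $\chi$ has rank at most one by Theorem \ref{kac}(2). Put $\dd^0=\dd$ and $\dd^{i+1}=\dd_*+[\dd^i,\dd^i]$. By nilpotency we reach $\dd^\nu=\dd_*$ for some $\nu$, and we then put $\dd^{\nu+1}=\ker\chi$.

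Fix a large $U$ for the rest of the proof. Let $B\subset\Hom(U,\dd)$ be the open set of surjections $\beta:L(U)_F\to\dd$. Its complement has codimension at least two. Let $X^\circ\subset X$ be its preimage. Each $\beta\in B$ gives a flag of subalgebras $L^i=\beta^{-1}(\dd^i)$ containing $\gamma$. Let $G$ be the closure over $k$ of the set of these flags in a product of Grassmannians of $(L/\gamma)(U)$. It is a projective variety on which $\mathfrak D(U)$ acts, with tautological subalgebras $\LL^i\subset\OO_G\ot L(U)$. Its Pl\"ucker coordinates come from a map of T-modules $P\to\OO_\dd$, where $P$ is a tensor product of exterior powers of the even and odd parts of $L/\gamma$. We use them to regard local sections of $\OO_G(j)$ as functions on open subsets of $B$.

\begin{lem}\label{free}
Locally on $G$, the Lie superalgebra $\LL^\nu$ is free on finitely many generators $w_1,w_2,\dots$, with $w_i\in\LL^{\nu+1}$ for $i\geq2$. Moreover $k(G)\subset\Frac C(U)$.
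\end{lem}
\begin{proof}
Each $\LL^{i+1}$ contains $[\LL^i,\LL^i]$, and the quotient is locally free. It is odd for $i<\nu$, and of rank at most one for $i=\nu$. In a free Lie superalgebra on an odd $x$ and further variables $z_j$, the kernel of the coefficient of $x$ is free on $[x,x]$, the $z_j$ and the $[x,z_j]$, by Lazard elimination. Applying this repeatedly, with linear changes of generators, gives the first claim.

The flag at the generic point is determined by the quotient $\h_\Omega$ of $L_\Omega$. Indeed, $S$ is the only minimal ideal of $\h$, and $\s\ot\Lambda_+$ is the only maximal ideal of $S$. So the flag is fixed by every automorphism of $\Omega$ which fixes the traces on $S$.
\end{proof}

For $\rho\in X^\circ$ lying over $\beta$, the subalgebra $L^\nu$ acts on $\s=S/(\s\ot\Lambda_+)$. Call the resulting map $h:L^\nu\to\Der\s$ the \emph{holonomy} of $\rho$. Let $Y$ be the variety of pairs $(\beta,h)$, where $h$ is any homomorphism lifting $\chi\beta$. By Lemma \ref{free}, it is an affine bundle over $B$, with local coordinates $h(w_i)$. The next lemma is a form of Blattner's realization theorem \cite{Bl}.

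\begin{lem}\label{shapiro}
The map $X^\circ\to Y$ is a principal bundle for the group $\exp(\s\ot\Lambda_+)_{\bar0}$, and $S\cong\Coind_{L^\nu}^L\s$ at each point of $X^\circ$.
\end{lem}
\begin{proof}
Fix $\beta$. By transitivity $\Lambda=\Coind F$. Let $\mathfrak f$ be a Lie superalgebra and $h:L^\nu\to\mathfrak f$ a homomorphism. The Poincar\'e--Birkhoff--Witt theorem identifies $\Coind M$ with $M\ot\Lambda$ for every $\mathfrak f$-module $M$, naturally and compatibly with tensor products of modules. The action of $v\in L$, minus its action on $\Lambda$, is then given by a primitive element. So we obtain a homomorphism $L\to(\mathfrak f\ot\Lambda)\rtimes\Der\Lambda$ with holonomy $h$.

For any other homomorphism with the same action on $\Lambda$ and the same holonomy, the canonical map $M\ot\Lambda\to\Coind M$ is $\Lambda$-linear and is the identity modulo $\Lambda_+$. It is thus an isomorphism, given by a group-like element. So the two homomorphisms are conjugate by a unique element of $\exp(\mathfrak f\ot\Lambda_+)_{\bar0}$. All of this is valid over any commutative $F$-algebra. Apply it to $\mathfrak f=\Der\s$ and $\mathfrak f=\Out\s$, and use $\g'=\Der S\times_{\Out S}\dd$.
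\end{proof}

Consequently, the forms in $Z(U)$ are pulled back from relative forms on $Y\to B$.

\subsection{Step four.}
We construct an exact complex of such forms, as sheaves on $G$. Let $\RR$ be the sheaf of rings generated by $\OO_G$, $K(U)$ and the traces of the holonomy on $\s$. Let $\cc\subset\RR$ be the ideal generated by the image of $\cc_{\dim\s}$. It is nonzero, as generic holonomy acts irreducibly on $\s$. The traces on $S=\Coind\s$ are sums of traces on $\s$, so $C(U)$ consists of sections of $\RR$. Conversely, eigenvalues on $\s$ are eigenvalues on $S$, so $\RR$ is finite over $\OO_G\ot C(U)$.

Choose an integer $l$, a finite set $\Phi$ of linear functions on $\Der\s$, and a finite dimensional $\mathfrak D(U)$-stable $k$-subspace $\Psi\subset\OO_\dd(U)$. Since $\dd$ is nilpotent, $\Psi$ can be taken to contain any given finite set. Let $\FF$ be the $\RR$-span of the products of
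\begin{itemize}
\item a section of $\Psi\cdot\OO_G(-j)$, where $0\leq j\leq l$;
\item at most $l$ factors $\phi(h(v))$ or $d\phi(h(v))$, where $\phi\in\Phi$ and $v\in\LL^\nu$;
\item any number of factors from $d\RR$.
\end{itemize}
By Theorem \ref{shir}, each $\FF^q$ is coherent over $\OO_G\ot C(U)$, and it is $\mathfrak D(U)$-equivariant. Express finitely many generators of $C(U)Z(U)$ in the coordinates $h(w_i)$, on finitely many charts. This shows that the choices can be made so that $Z(U)\subset H^0(G,\FF^p)$. Put
$$\DD=\cc^2\FF+d(\cc^2)\FF\ \subset\ \cc\FF.$$

\begin{lem}\label{exact}
The complex $0\to\DD^0\to\DD^1\to\cdots$ is exact.
\end{lem}
\begin{proof}
On a chart, let $\eta$ be the derivation of $\LL^\nu$ with $\eta w_1=0$ and $\eta w_i=w_i$ for $i\geq2$. Since $w_i\in\LL^{\nu+1}$ for $i\geq2$, it defines an Euler field along the fibers of $Y\to B$. Contraction with it preserves $\FF$ and $\DD$. The operator $\Lie_\eta$ is diagonalizable, with nonnegative integer eigenvalues. A simple graded module for a single operator has dimension at most two, while $\dim\s\geq3$. So $\cc$ vanishes where $h(w_i)=0$ for all $i\geq2$, and the eigenvalues of $\Lie_\eta$ on $\DD$ are positive. Cartan's formula finishes the proof.
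\end{proof}

For $q\leq p$, the space $H^0(G,\DD^q(j))$ is a finite $C(U)$-module of forms on $X^\circ$. These forms extend to $X$. So it is the value at $U$ of a coherent $C$-module $M^q_j\subset\OO_{\g_q}$, where $\g_q=\g'\ltimes S^{\oplus q}$.

\begin{lem}\label{sections}
The modules $M^q_j$ are linked, and hence standard.
\end{lem}
\begin{proof}
Let $x$ be a generic even element of $\g_q$, and let $y_i$ be generalized eigenvectors of $\ad x$ with eigenvalues $\alpha_i$. Suppose that $f(x;y_1,\dots,y_s)\neq0$ for some $f\in(M_j^q)^{[s]}(x)$. We claim that all eigenvalues of $\ad x$ are rational linear combinations of the $\alpha_i$.

Otherwise $\g_q$ has a nontrivial $\mathbb Q$-grading in which $x$ and the $y_i$ have degree zero. The induced grading of $\g'$ is trivial on $\dd$ and nontrivial on $S$. Let $\g''$ be its part of degree zero. Then $X^\circ$ meets $\Hom(U,\g'')$ in a dense open set. At its points, the isomorphism $S\cong\Coind\s$ respects the gradings, so the grading of $\s$ is nontrivial. Since $\s=[\s,\s]$, at least two degrees occur. The holonomy preserves this grading, so $\cc$ vanishes at these points. Hence all elements of $M^q_j$ vanish over $\g''$, which is a contradiction.

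The space $(M_j^q)^{[s]}(x)$ thus embeds in a sum of joint generalized eigenspaces of the $t_i$, on each of which any $c\in C_S(x)$ acts by a polynomial in the $\alpha_i$ with coefficients in $k$. So $c$ acts integrally over $k[t_1,\dots,t_s]$. As the space is finite over $K(x)C_S(x)$, the lemma follows.
\end{proof}

Call a $K(U)$-module with a compatible action of $\mathfrak D(U)$ \emph{negligible} if its tensor product with $W(U)$ is noetherian for every T-module $W$ of finite length. Negligible modules form a Serre class, closed under such tensor products. It contains the values at $U$ of small linked coherent modules.

\begin{lem}\label{higher}
For $i>0$ and $q\leq p$, the module $H^i(G,\DD^q(j))$ is negligible.
\end{lem}
\begin{proof}
For large $j$ it is zero by Serre's theorem. We use descending induction on $j$. Let $n=\dim P(U)$, and consider the exact Koszul complex
$$0\to\wedge^nP(U)\ot\DD^q(j)\to\wedge^{n-1}P(U)\ot\DD^q(j+1)\to\dots\to\DD^q(j+n)\to0.$$
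By Lemma \ref{sections}, its complex of global sections is the value at $U$ of a complex of linked coherent modules of level at most $e$. Let $H$ be a cohomology module of the latter. After tensoring with $\Frac C(U)$, all our sheaves are supported at one point, by Lemma \ref{free}. So $H(U)$ is killed by $\mathfrak a(U)$ for a nonzero ideal $\mathfrak a\subset C$. It is therefore the value of the small module $H/\mathfrak aH$, and is negligible.

Modulo negligible modules, the Koszul complex is an acyclic resolution of its first term. So the higher cohomology of that term is negligible. Since $\wedge^nP(U)$ is one dimensional, the lemma follows.
\end{proof}

By Lemmas \ref{exact} and \ref{higher}, the closed forms in $M_0^p(U)$, modulo $dM_0^{p-1}(U)$, form a negligible module. The module $M_0^{p-1}$ is noetherian by the induction on $r$ (it is zero if $p=0$). So $Z\cap M^p_0$ is noetherian. Finally, $\cc^2$ kills $\FF^p/\DD^p$, and $\RR$ is algebraic over $C(U)$. Hence $CZ/(CZ\cap M_0^p)$ is a torsion subquotient of $N$, and so is small. Thus $Z$ is noetherian. This completes the proofs of Theorems \ref{noeth} and \ref{acc}. \qed

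\section{Proof of Theorem \ref{main} and Corollary \ref{super}}\label{mainpf}

Let $\mathsf L$ be the ordinary free Lie algebra of countable rank, and $\mathsf A$ its enveloping algebra. Let $\mathsf I\subset\mathsf L$ be the ideal of identities of $\g$, and let $T\neq0$ be the ideal of identities of $\Ad(\g)$. Put $T'=\mathsf A_+T$. Then $T\mathsf L\subset\mathsf I$, so $T'\mathsf L\subset[\mathsf L,\mathsf I]$. Identities which generate $\mathsf I$ modulo $[\mathsf L,\mathsf I]$ generate $\mathsf I$, by induction on degree. So it suffices to prove the ascending chain condition for ideals of identities containing $T'\mathsf L$.

By the theorem of Amitsur and Regev \cite{AR}, the Young diagrams in the multilinear parts of $\mathsf A/T'$ lie in a fixed hook. The multilinear part of $\mathsf L/T'\mathsf L$ of degree $m$ is a quotient of the representation induced from that of $\mathsf A/T'$ of degree $m-1$. So its diagrams lie in a fixed hook as well. By Schur--Weyl duality for superspaces \cite{BR}, there is then a single $U$ such that an ideal of identities $\mathsf J\supset T'\mathsf L$ is determined by the subspace $\mathsf J(U)\subset L(U)$ obtained by evaluating its multilinear elements with the sign rule. This subspace is stable under $\mathfrak D(U)$ and contains $T'(U)L(U)$, where $T'(U)\subset A(U)$ is defined in the same way.

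The superalgebra $A(U)/T'(U)$ is finitely generated, and its even part is a PI-algebra. So it is a PI-algebra \cite{BC}, and it satisfies $T_n$ for some $n$ by Theorem \ref{kemer}. Thus every $\mathsf J(U)$ contains $(T_nL)(U)$, and Theorem \ref{acc} gives the chain condition.

If $R$ is an associative PI-algebra, then $\Ad(R)$ is a subquotient of $R^1\ot(R^1)^{\mathrm{op}}$, where $R^1$ is $R$ with a unit adjoined. This is a PI-algebra by Regev's theorem \cite{Re}. So every Lie algebra in the variety generated by $R$ satisfies the identities $T\mathsf L$ for some $T\neq0$, and Theorem \ref{main} is proved.

Finally, let $\mathsf I\subset L$ be the ideal of graded identities of a Lie superalgebra of dimension $n$. Then $T_nL\subset\mathsf I$. Since $T_{n+1}\subset T_1T_n\subset A_+T_n$ (the product $T_1T_n$ is the ideal of identities of a block triangular matrix algebra; see \cite{AKK}), we have $T_{n+1}L\subset[L,\mathsf I]$. By Theorem \ref{acc}, $\mathsf I$ is finitely generated modulo $[L,\mathsf I]$, and hence finitely generated. This proves Corollary \ref{super}. \qed

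\end{document}
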